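\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\setlist[enumerate]{label=(\roman*)}

\newcommand{\F}{\mathbb F}
\newcommand{\Fbar}{\overline{\mathbb F}}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cL}{\mathcal L}
\newcommand{\sH}{\mathsf H}
\newcommand{\sC}{\mathsf C}
\newcommand{\sO}{\mathsf O}
\newcommand{\bH}{\mathbf H}
\DeclareMathOperator{\Hur}{Hur}
\DeclareMathOperator{\Conf}{Conf}
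\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator*{\colim}{colim}

\title{Regular Galois Groups over a Fixed Finite Field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a finite group $G$ is the Galois group of a regular extension of $\F_q(T)$ as soon as $q$ is large with respect to the nonabelian composition factors of $G$ and prime to the orders of their automorphism groups. The bound is explicit and does not involve the order of $G$. In characteristic $p\ge5$, factors of Lie type in characteristic $p$ may be arbitrarily large. For instance, once $p$ is large in terms of $n$, every finite subgroup of $\GL_n(\C)$ or of $\GL_n(\Fbar_p)$ is a regular Galois group over $\F_p$. The proof combines a point count on twisted Hurwitz spaces with a tower of rational function fields in which the obstructions to embedding problems vanish.

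\medskip\noindent\textbf{MSC 2020:} 12F12 $\cdot$ 14H30 $\cdot$ 11R58 $\cdot$ 55R80
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Motivation and previous work}

Let $q$ be a power of a prime $p$. A finite group $G$ is \emph{regular over $\F_q$} if it is the Galois group of an extension of $\F_q(T)$ in which $\F_q$ is algebraically closed. The regular inverse Galois problem asks whether every finite group has this property. Malle's conjecture goes further and predicts how many such extensions there are.

Hurwitz spaces answer these questions when $q$ is large in terms of $G$; see \cite{Deb} for a survey. Existence follows from work of Fried and V\"olklein \cite{FV} and of Pop \cite{Pop}. For $q$ prime to $|G|$, the papers \cite{EVW,ETW} reduced counting to the homology of Hurwitz spaces. Seguin \cite{Seg} determined how the number of components grows, and found a quotient $H_2(G,c)$ of the Schur multiplier in its leading coefficient. Landesman and Levy \cite{LL1,LL2} computed the higher homology in a stable range and deduced a form of Malle's conjecture. Refinements appear in \cite{ES,Ma,San}. In all these results, the lower bound on $q$ depends on $G$ itself. This is built into the method: the unstable homology is estimated by the degree of the Hurwitz space over the configuration space, and $q$ has to absorb this degree.

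Over a fixed finite field, only special families are known. Solvable groups are covered by Shafarevich's theorem \cite[\S9.6]{NSW}. Lang's isogeny gives groups of Lie type in characteristic $p$ \cite{Nori}, and Matzat's GAR-realizations allow certain simple groups to be stacked \cite[Chapter~IV]{MM}. Groups with both abelian and nonabelian composition factors are harder, because nonsplit embedding problems are obstructed. To our knowledge, there was no finite field over which all Frattini covers of $A_5$ were known to be regular.

\subsection{Approach of this work}

We keep $q$ fixed and build $G$ one chief factor at a time.
\begin{itemize}
\item
Hurwitz spaces are used only for simple groups $S$. The earlier steps of the construction force us to work on an arbitrary curve, with an arbitrary twisted form of $S$, and the bound on $q$ must not depend on these data. We count twisted covers with one new branch place, at which inertia has order $2$.
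\item
Obstructions are removed by pulling back along $T\mapsto T^m$, which keeps the base curve rational. If $b\in\Fbar_q^\times$ has order divisible by $\ell$, then its $\ell^j$-th roots generate fields containing more and more roots of unity of $\ell$-power order. Brauer classes ramified at such points therefore die in the tower. This is modelled on Iwasawa's use of the cyclotomic tower \cite{Iwa}.
\item
The two parts fit together because, for odd $q$, one of $b$ and $-b$ has even order. A single branch place with inertia of order $2$ can thus be put in good position by the substitution $T\mapsto-T$.
\end{itemize}

Our topological input, Theorem~\ref{thm:homology}, is a variant of results of Landesman and Levy \cite{LL2} and of Ellenberg and Shusterman \cite{ES}. We prove it here because we need twisted covers and an explicit range that is uniform in the surface. The case of the disc is taken from \cite{LL1}. The arc complex argument adapts an idea of Putman \cite{Put}, and the stable value uses the averaging argument of Etingof and Gra\~na \cite{EG}. Prime branch loci are detected by exterior powers, as in \cite{ES}.

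\subsection{Presentation of the results}

\subsubsection{Main theorem.}

\begin{theorem}\label{thm:main}
Let $q$ be a power of $p$, and let $G$ be a finite group. Assume that each nonabelian composition factor $S$ of $G$ satisfies one of the following conditions:
\begin{enumerate}
\item $q>(4|S|)^{8|S|}$ and $p\nmid|\Aut(S)|$;
\item $p\ge5$ and $S$ is of Lie type in characteristic $p$.
\end{enumerate}
Then $G$ is regular over $\F_q$.
\end{theorem}

Theorem~\ref{thm:reduction} reduces this statement to a property of simple groups, which we call flexibility. That property is Theorem~\ref{thm:large} in case (i) and Proposition~\ref{prop:lie} in case (ii).

\subsubsection{Consequences.}

Regularity is preserved by extension of the constant field, and the primes dividing $|\Aut(S)|$ are at most $|S|$. This gives:

\begin{corollary}
If $p>(4B)^{8B}$, then every finite group whose nonabelian composition factors have order at most $B$ is a regular Galois group over every field of characteristic $p$.
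\end{corollary}

This applies to all Frattini covers of a given group at once. Next, for each $n$ there is a number $J(n)$ with the following property: a nonabelian composition factor of a finite subgroup of $\GL_n$ over a field has order at most $J(n)$, unless it is of Lie type in the characteristic of that field. This is due to Jordan in characteristic $0$ and to Larsen and Pink \cite[Theorem~0.2]{LP} in general. Hence:

\begin{corollary}
For each $n$ there is a number $p_0(n)$ such that, for all primes $p>p_0(n)$, every finite subgroup of $\GL_n(\C)$ or of $\GL_n(\Fbar_p)$ is regular over $\F_p$.
\end{corollary}

\subsubsection{Scope.}

We do not solve the regular inverse Galois problem over $\F_q$ in full: nonabelian simple groups outside (i) and (ii) are not treated. We also obtain no asymptotic count for $G$ itself. Theorem~\ref{thm:reduction} shows that flexibility of the remaining simple groups would settle the existence problem.

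\subsection{Outline}

\begin{itemize}
\item Section~\ref{sec:objects} fixes the terminology and states the facts we need about simple groups.
\item Sections~\ref{sec:range} and~\ref{sec:value} compute the homology of twisted Hurwitz spaces in low degrees (Theorem~\ref{thm:homology}).
\item Section~\ref{sec:flexible} proves that the simple groups in Theorem~\ref{thm:main} are flexible.
\item Section~\ref{sec:tower} passes from simple groups to arbitrary groups. It does not use the topology of Sections~\ref{sec:range} and~\ref{sec:value}.
\end{itemize}

\section{Presentation of the objects}\label{sec:objects}

\subsection{General conventions}

Homology has rational coefficients unless stated otherwise. The absolute Galois group of a field $K$ is $\Gal_K$, and homomorphisms and cocycles on it are continuous. A \emph{function field} is a global field with constant field exactly $\F_q$. The multiplicative order of $b\in\Fbar_q^\times$ is $\ord(b)$.

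\subsection{Simple groups}\label{ss:simple}

Let $S$ be a nonabelian finite simple group. We use three consequences of the classification.
\begin{enumerate}[label=(S\arabic*)]
\item $S$ has a conjugacy class of involutions that is stable under $\Aut(S)$ \cite[Lemma~12.1]{FGS}. We fix such a class $c$.
\item A subgroup of $S$ that meets every $\Aut(S)$-orbit in $S$ is equal to $S$ \cite[Proposition~2]{Saxl}.
\item In the universal central extension of $S$, the kernel $H_2(S,\Z)$ is generated by commutators of lifts of commuting elements of $S$. This is the vanishing of the Bogomolov multiplier \cite[Corollary~1.2]{Kun}.
\end{enumerate}

Let $U$ be the group with generators $[g]$, for $g\in c$, and relations $[g][h]=[ghg^{-1}][g]$. Since $S$ is perfect, \cite[Theorem~2.5]{Wood} gives $U\simeq S_c\times\Z$; see also \cite[\S4.1]{Seg}. Here each $[g]$ has degree $1\in\Z$, and $S_c$ is a quotient of the universal central extension of $S$. The kernel $H_2(S,c)$ of $S_c\to S$ is central in $U$.

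\subsection{Twisted covers and Hurwitz spaces}\label{ss:covers}

Let $\Sigma$ be a compact connected oriented surface with nonempty boundary. Fix a point $*$ on a boundary circle $\partial_0$. Let $\cS$ be a locally constant sheaf of groups on $\Sigma$ with $\cS_*=S$, and let $\rho:\pi_1(\Sigma,*)\to\Aut(S)$ be its monodromy. By (S1), the class $c$ makes sense in every stalk.

Let $\Conf_n(\Sigma)$ be the space of $n$-element subsets of the interior of $\Sigma$, and let $\sgn$ be its sign local system. A \emph{cover branched at $D\in\Conf_n(\Sigma)$} is an $\cS$-torsor on $\Sigma\setminus D$ whose monodromy around each point of $D$ lies in $c$. For a finite set $Y\subset\partial\Sigma$ containing $*$, a \emph{marking} is a choice of a point above each $y\in Y$. Isomorphism classes of marked covers form a finite covering space $\Hur_n(\Sigma,Y)\to\Conf_n(\Sigma)$.

A cover marked at $*$ is the same as a homomorphism
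\[
\varphi:\pi_1(\Sigma\setminus D,*)\to S\rtimes\Aut(S)
\]
that lifts $\rho$ and sends the loops around points of $D$ into $c$. The \emph{label} of an arc from $*$ to $d\in D$ is the image of the loop that follows the arc, turns around $d$, and comes back.

\begin{definition}\label{def:level}
A \emph{type} $\tau$ assigns an isomorphism class of $\cS$-torsors to each boundary circle. A circle has \emph{kind} $x\in S$ if $\cS$ is constant along it and the assigned monodromy, carried to $*$ along some path, is conjugate to $x$ in $S$. The type has \emph{level $k$} if there are pairwise disjoint sets $P_x$, for $x\in S\setminus\{1\}$, each consisting of $2k$ circles of kind $x$ other than $\partial_0$.
\end{definition}

We write $\Hur_n(\Sigma,\tau)$ for the space of unmarked covers of type $\tau$. We write $\Hur_n^*\subset\Hur_n(\Sigma,\{*\})$ for the union of the components on which the type agrees with $\tau$ on all circles other than $\partial_0$.

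\subsection{Stabilization}\label{ss:stab}

Let $J\subset\partial\Sigma$ be a closed interval that meets $Y$ exactly in one of its endpoints $y$. Let $g\in c\subset\cS_y$. Gluing along $J$ a square that contains one branch point, with label $g$ as seen from $y$, defines a map
\[
s_{J,g}:\Hur_n(\Sigma,Y)\to\Hur_{n+1}(\Sigma,Y).
\]
Stabilizations along disjoint intervals commute. We fix one interval $J_0$ with endpoint $*$ and put $s_g=s_{J_0,g}$. We choose its side so that $s_g$ multiplies the monodromy along $\partial_0$ on the left by $g$. Then $s_gs_h$ is homotopic to $s_{ghg^{-1}}s_g$.

For configuration spaces, every such stabilization induces an isomorphism $H_i(\Conf_n(\Sigma))\to H_i(\Conf_{n+1}(\Sigma))$ when $n\ge2i$ \cite[Appendix to \S5]{Segal}.

\subsection{Flexible groups}\label{ss:flexible}

A \emph{datum} for $S$ consists of:
\begin{itemize}
\item a function field $K$ and a homomorphism $\rho:\Gal_K\to\Aut(S)$ with $\rho(\Gal_{K\Fbar_q})=\rho(\Gal_K)$;
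\item a set $\cZ$ of places on whose decomposition groups $\rho$ is trivial, such that for some $d\ge1$, the set $\cZ$ contains a place of degree $dm$ for every large $m$;
\item a finite nonempty set $Z_0$ of places, disjoint from $\cZ$, containing those at which $\rho$ is ramified.
\end{itemize}
We may always replace $d$ by a multiple. A cocycle $\xi:\Gal_K\to S$ for the action $\rho$ is \emph{unramified} at a place if its restriction to an inertia group there is a coboundary.

\begin{definition}\label{def:flexible}
The group $S$ is \emph{flexible over $\F_q$} if for every datum there is a cocycle $\xi$ with the following properties.
\begin{enumerate}[label=(\alph*)]
\item There are distinct places $z_x\in\cZ$, for $x\in S\setminus\{1\}$, such that $\xi$ maps an inertia group at $z_x$ onto a conjugate of $\langle x\rangle$.
\item Outside $\cZ$, the cocycle is unramified, with at most one exception $w$. If this exception occurs, then $q$ is odd, $w\notin Z_0$, and $\xi$ maps inertia at $w$ onto a group of order $2$.
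\end{enumerate}
\end{definition}

\subsection{Chart of notations}

\begin{center}
\begin{tabular}{|l|l|l|}
\hline
\bf Notation & \bf Reference & \bf Short description\\
\hline
$c$, $U$, $S_c$, $H_2(S,c)$ & \S\ref{ss:simple} & class of involutions and associated groups\\
$\Hur_n(\Sigma,Y)$, $\Hur_n(\Sigma,\tau)$, $\Hur_n^*$ & \S\ref{ss:covers} & twisted Hurwitz spaces\\
$s_{J,g}$, $s_g$ & \S\ref{ss:stab} & stabilization maps\\
$\cZ$, $Z_0$ & \S\ref{ss:flexible} & places where ramification is allowed, forbidden\\
$\sH_i$, $\sC_i$, $\sO$ & Section~\ref{sec:value} & stable homology, stable components\\
\hline
\end{tabular}
\end{center}

\section{Homology of twisted Hurwitz spaces. Part 1: the stable range}\label{sec:range}

The setting of this section and the next one is that of \S\ref{ss:covers}. Together they prove:

\begin{theorem}\label{thm:homology}
Let $\tau$ be a type of level $k\ge2$, and let $n>|S|k$. For all $i\le k-2$:
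\begin{enumerate}
\item the map $H_i(\Hur_n(\Sigma,\tau))\to H_i(\Conf_n(\Sigma))$ is an isomorphism;
\item $H_i(\Hur_n(\Sigma,\tau);\sgn)=0$.
\end{enumerate}
\end{theorem}

The proof has four steps:
\begin{itemize}
\item Lemma~\ref{lem:arcs} shows that a complex of arcs with prescribed label is highly acyclic.
\item Proposition~\ref{prop:stability} deduces homological stability.
\item Proposition~\ref{prop:value} computes the stable homology of each component.
\item Proposition~\ref{prop:components} counts the stable components.
\end{itemize}

\subsection{Arcs with a prescribed label}

A \emph{system of arcs} is an isotopy class of families of embedded arcs that join one boundary point to distinct marked points and are otherwise disjoint. On a connected surface with $m$ marked points, the systems issuing from a given boundary point form an $(m-2)$-connected simplicial complex \cite[Proposition~7.2]{HW}.

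Fix $g\in c$. For a cover $\varphi$ marked at $*$ and branched at $D$, let $\cX(\varphi)$ be the complex of systems of arcs from $*$ to $D$ all of whose labels equal $g$.

\begin{lemma}\label{lem:arcs}
Let $i\ge-1$, and assume $|D|\ge|S|(i+2)$. Assume that there are disjoint sets $P_x$, for $x\in S\setminus\{1\}$, each consisting of at least $2(i+2)$ circles other than $\partial_0$, around which the monodromy of $\varphi$ lies in the $\Aut(S)$-orbit of $x$. Then $\widetilde H_i(\cX(\varphi))=0$.
\end{lemma}

\begin{proof}
We use induction on $i$; reduced homology vanishes in degrees below $-1$. Shrink the circles of the sets $P_x$ to punctures. We shall cut the surface along auxiliary arcs, one after another: first $|c|+1$ arcs ending in $D$, then one arc ending in each $P_x$. Each arc starts at a new point of $\partial_0$, lying between $*$ and the previous starting points.

Suppose that some of these cuts have been made, and let $\cX'\subset\cX(\varphi)$ be the complex of the cut surface. Let $P$ be the set in which the next arc must end, so $P$ is what remains of $D$ or is one of the $P_x$. We have $|P|\ge i+2$. Let $\mathcal A$ be the complex of systems of arcs from the next starting point to $P$. For $\sigma'\in\mathcal A$, let $\cX'_{\sigma'}$ be the complex of the surface cut further along $\sigma'$.

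Consider the double complex spanned by disjoint pairs $(\sigma,\sigma')$, where $\sigma\in\cX'$ has dimension $a\ge-1$ and $\sigma'\in\mathcal A$ has dimension $b\ge-1$. For fixed $\sigma$, the simplices $\sigma'$ form a $(|P|-a-3)$-connected complex. So the total complex has no homology in degree $i-1$. The other filtration gives a spectral sequence with
\[
E^1_{b,a}=\bigoplus_{\dim\sigma'=b}\widetilde H_a(\cX'_{\sigma'}).
\]
If $b\ge1$, the surface cut along $\sigma'$ has lost at most $|c|+b+1\le|S|b$ points of $D$, and at most $b+1\le2b$ points of each $P_x$. By induction, $E^1_{b,i-b}=0$. Hence $E^1_{0,i}\to E^1_{-1,i}$ is onto. In other words, $\widetilde H_i(\cX')$ is spanned by classes that survive one more cut.

It follows that $\widetilde H_i(\cX(\varphi))$ is spanned by classes from subcomplexes $\cX''$ obtained by making all the cuts. The auxiliary arcs, with the boundary segment joining them to $*$, have as neighbourhood a disc $\Delta$. The arcs of $\cX''$ can be drawn outside $\Delta$. It suffices to find in $\Delta$ an arc from $*$ to $D$ with label $g$, because $\cX''$ then lies in the star of that vertex.

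On $\Delta$ the sheaf $\cS$ is constant, and the cover is described by a tuple of elements of $S$. Two of the $|c|+1$ entries that come from $D$ are equal, say to $h$. Braid them to the front without changing them. The other entries include an $\Aut(S)$-conjugate of every $x\ne1$, so they generate $S$ by (S2). The block $(h,h)$ has product $1$. Sliding it around the other points therefore conjugates it by an arbitrary element of $S$ (see \cite[\S2.5]{Seg}). We can thus turn it into $(g,g)$, which gives the required arc.
\end{proof}

\subsection{Homological stability}

\begin{proposition}\label{prop:stability}
Let $\tau$ have level $k$, let $i\le k-2$, and let $g\in c$.
\begin{enumerate}
\item If $n\ge|S|(i+2)$, then $s_g:H_i(\Hur^*_{n-1})\to H_i(\Hur^*_n)$ is an isomorphism.
\item If $n>|S|(i+2)$, then $H_i(\Hur_n^*;\sgn)=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
The space $\Conf_n(\Sigma)$ is aspherical. Its fundamental group $B_n$ acts on arcs and on the fibre $F_n$ of $\Hur^*_n$, and $H_j(\Hur_n^*)=H_j(B_n;\Q[F_n])$. Shrinking arcs towards $*$ shows that $B_n$ is transitive on systems of $a+1$ arcs to $D$. The stabilizer of a system is the braid group $B_{n-a-1}$ of the cut surface. If all labels of the system are $g$, the cover is determined by its restriction to the cut surface, which is an arbitrary element of $F_{n-a-1}$.

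The sum over $\varphi\in F_n$ of the augmented chain complexes of $\cX(\varphi)$ therefore has $\operatorname{Ind}_{B_{n-a-1}}^{B_n}\Q[F_{n-a-1}]$ in degree $a$. By Lemma~\ref{lem:arcs}, for $n\ge|S|(i+2)$ we obtain a spectral sequence with
\[
E^1_{a,j}=H_j(\Hur^*_{n-a-1})\quad(a\ge-1),\qquad E^\infty_{a,j}=0\ \text{ for }a+j\le i.
\]
The faces of a simplex differ by braids of its $a+1$ endpoints. These braids fix $(g,\dots,g)$ and centralize $B_{n-a-1}$, so every face map induces $s_g$. Thus $d^1:E^1_{a,j}\to E^1_{a-1,j}$ is $s_g$ for even $a$ and zero for odd $a$.

We prove (i) by induction on $i$. If $j<i$ and $a+j\le i+1$, then $n-a-1\ge|S|(j+2)$, so $E^2_{a,j}=0$. Hence $E^2_{-1,i}$ and $E^2_{0,i}$ survive to $E^\infty$ and must vanish. These groups are the cokernel and the kernel of $s_g$.

For (ii), tensor the complex with $\sgn$. By induction, $E^1_{a,j}=0$ when $j<i$ and $a+j=i$. So $s_g$ is onto $H_i(\Hur^*_n;\sgn)$ whenever $n\ge|S|(i+2)$. For $n>|S|(i+2)$, the map $s_g^2$ is then onto as well. The half twist of the two added points fixes the covers, centralizes $B_{n-2}$, and has sign $-1$. So $s_g^2=-s_g^2$, and the target is zero.
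\end{proof}

\section{Homology of twisted Hurwitz spaces. Part 2: the stable value}\label{sec:value}

Let $\omega$ be the composite of the maps $s_g^2$ for $g\in c$. It inserts a \emph{packet}: a small disc with $2|c|$ branch points and trivial boundary monodromy. A block with product $1$ commutes with every other block up to braids. So on $\pi_0$, the order of the factors is irrelevant and $\omega$ commutes with each $s_g$. For $n\in\Z$, take colimits along $\omega$:
\begin{gather*}
\sH_i(\Sigma,Y)_n=\colim_aH_i(\Hur_{n+2a|c|}(\Sigma,Y)),\qquad
\sO(\Sigma,Y)_n=\colim_a\pi_0\Hur_{n+2a|c|}(\Sigma,Y),\\
\sC_i(\Sigma)_n=\colim_aH_i(\Conf_{n+2a|c|}(\Sigma)).
\end{gather*}

\begin{proposition}\label{prop:value}
The set $\sO(\Sigma,Y)_n$ is finite, and the projection $\Hur\to\Conf\times\pi_0\Hur$ induces an isomorphism
\[
\sH_i(\Sigma,Y)_n\simeq\sC_i(\Sigma)_n\otimes\Q[\sO(\Sigma,Y)_n].
\]
\end{proposition}

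We shall cut $\Sigma$ down to a disc. Two lemmas control the effect of one cut.

\subsection{An averaging lemma}

Let $O$ be a finite set on which each $g\in c$ acts by a permutation, in such a way that
\begin{equation}\label{eq:rack}
g\cdot(h\cdot z)=(ghg^{-1})\cdot(g\cdot z).
\end{equation}
Let $\overline O$ be the set of orbits. Let $V$ be a $\Q$-vector space with a unipotent automorphism $u$. Let $g$ act on $N=V\otimes\Q[O]$ by $u\otimes g$. Define a complex $C_j(N)=N\otimes\Q[c^j]$ by
\begin{multline}\label{eq:diff}
d(z;g_1,\dots,g_j)=\sum_{a=1}^j(-1)^a\big[(z;g_1,\dots,\widehat{g_a},\dots,g_j)\\
-(g_a\cdot z;g_1,\dots,g_{a-1},g_ag_{a+1}g_a^{-1},\dots,g_ag_jg_a^{-1})\big].
\end{multline}
Let $\overline C_j=V\otimes\Q[\overline O]$, with differential $\sum_{a=1}^j(-1)^a(1-u)$. The following is essentially in \cite{EG}.

\begin{lemma}\label{lem:average}
The map $C(N)\to\overline C$ that forgets the labels is a quasi-isomorphism.
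\end{lemma}

\begin{proof}
By filtering $V$, we reduce to $V=\Q$ and $u=1$. Then $\overline C$ has zero differential. The operator $\mathsf m=|c|^{-1}\sum_{g\in c}g$ on $N$ commutes with each $g$, by \eqref{eq:rack}. It is an average of isometries, so $1-\mathsf m$ is invertible on the orthogonal complement $N'$ of the invariants. Put
\[
\eta(z;g_1,\dots,g_j)=|c|^{-1}\sum_{g\in c}(z;g_1,\dots,g_j,g).
\]
Formula \eqref{eq:diff} gives $d\eta-\eta d=(-1)^{j+1}(1-\mathsf m)$ in degree $j$. Hence $C(N')$ is acyclic. Since $N'$ maps to zero in $\Q[\overline O]$ and the invariants map isomorphically onto it, the statement in each degree reduces to the case $N=\Q$.

In that case the term $a=j$ of \eqref{eq:diff} vanishes. Regarding the last label as a coefficient gives $H_j(C(\Q))=H_{j-1}(C(\Q[c]))$ for $j\ge1$, where $c$ acts on itself by conjugation. This action is transitive, and we conclude by induction on $j$.
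\end{proof}

\subsection{Stabilizing at different places}

\begin{lemma}\label{lem:places}
Let $J^+$ and $J^-$ be disjoint intervals as in \S\ref{ss:stab}, both disjoint from $J_0$.
\begin{enumerate}
\item The maps $s_g$ and $s_{J^\pm,g}$ are bijective on $\bigsqcup_n\sO(\Sigma,Y)_n$.
\item The stabilizations $s^\pm$ at $J^\pm$ are bijective on $\bigoplus_n\sC_i(\Sigma)_n$, and $s^-(s^+)^{-1}$ is unipotent.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) A packet inserted at $J^\pm$ can be slid to $J_0$ without changing the rest of the marked cover. Its labels change by an automorphism of $S$, which only permutes the pairs $(g,g)$. So inserting a packet at any of the three intervals induces $\omega$ on $\pi_0$, and $\omega$ is bijective on the colimit. Any pair $(g,g)$ can be placed first or last in the packet. Hence each stabilization is injective and surjective.

(ii) Bijectivity was recalled in \S\ref{ss:stab}. For unipotence we use Dold's transfer argument \cite{Dold}. Let $t$ be the operator on $\bigoplus_nH_i(\Conf_n(\Sigma))$ that sums over all ways of deleting one point. Then $ts^\pm-s^\pm t=1$. It follows that this space is $\Q[s^+]\otimes\ker t$. By stability, $\ker t$ is concentrated in finitely many degrees $n$. The operator $s^+-s^-$ raises $n$ and commutes with $t$ and with $s^+$. It is therefore nilpotent, and so is $1-s^-(s^+)^{-1}$ on the colimit.
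\end{proof}

\subsection{Proof of Proposition~\ref{prop:value}}\label{ss:cut}

Forgetting part of a marking is the quotient by a finite group. By taking coinvariants, we see that it is enough to treat any larger set $Y$. We use induction on the rank $r$ of the free group $\pi_1(\Sigma)$.

\paragraph{The disc.}
If $r=0$, additional markings only multiply the space by a finite set, so we may take $Y=\{*\}$. Then $\sO(\Sigma,Y)_n$ is the degree $n$ part of $U$, which is finite. Covers in the image of $\omega$ are connected. By \cite[Theorem~1.4.2]{LL1}, if $n$ is large in terms of $i$, then every component of the space of connected marked $S$-covers of the disc with $n$ branch points in $c$ maps isomorphically to $\Conf_n$ on $H_i$. This is the assertion.

\paragraph{Cutting along an arc.}
If $r>0$, choose a nonseparating properly embedded arc $I$, disjoint from $J_0$ and $Y$. Add one endpoint $y$ of $I$ to $Y$. Cutting along $I$ gives a connected surface $\Sigma'$ of rank $r-1$, with two new boundary intervals $I^\pm$. Let $Y'$ be obtained from $Y$ by replacing $y$ with the corresponding endpoints $y^\pm$ of $I^\pm$. Write $s_g^\pm=s_{I^\pm,g}$.

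Stratify $\Conf_n(\Sigma)$ by the number $j$ of points on $I$. The $j$-th stratum is the product of an open simplex and $\Conf_{n-j}(\Sigma')$. It has codimension $j$ and trivial normal bundle. Number the points on $I$ starting from $y$, and measure their labels along the negative side of $I$. A marked cover above the stratum is then the same as an element of $\Hur_{n-j}(\Sigma',Y')\times c^j$. The stratification is compatible with $\omega$. We obtain a spectral sequence
\[
E^1_{j,i}=\sH_i(\Sigma',Y')_{n-j}\otimes\Q[c^j]\ \Longrightarrow\ \sH_{i+j}(\Sigma,Y)_n.
\]
Its differential is $d^1=\sum_a(-1)^a(\partial_a^+-\partial_a^-)$, where $\partial_a^\pm$ pushes the $a$-th point off $I$ to the side $\pm$.

The map $\partial_a^+$ leaves the other labels unchanged, and applies to the first factor some stabilization $s_h^+$. The map $\partial_a^-$ applies $s^-_{g_a}$ and conjugates the later labels by $g_a$; as $g_a$ is an involution, no choice of convention is involved. By induction and Lemma~\ref{lem:places}, all the $s_h^\pm$ are invertible.

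\paragraph{A change of coordinates.}
Replace the first factor of an element of $E^1_{j,i}$ by the class $z\in N:=\sH_i(\Sigma',Y')_n$ obtained by pushing all $j$ points to the positive side, and keep the labels. This identifies $E^1_{j,i}$ with $N\otimes\Q[c^j]$. The map $\partial_a^+$ now just deletes $g_a$.

To compute $\partial_a^-$, push all points except the $a$-th to the positive side, and call the resulting class $z'$. The remaining point has label $g_a$ as seen from either side. Pushing it to the positive side gives $z=s^+_{g_a}z'$, and pushing it to the negative side gives $s^-_{g_a}z'$. So $d^1$ is given by \eqref{eq:diff}, with
\[
g\cdot z=s_g^-(s_g^+)^{-1}z.
\]
Pushing two points to the negative side in either order gives the same result, and this is the relation \eqref{eq:rack}.

\paragraph{Comparison.}
By induction, $N=V\otimes\Q[O]$ with $V=\sC_i(\Sigma')_n$ and $O=\sO(\Sigma',Y')_n$. The element $g$ acts by $u\otimes g$, where $u$ is unipotent by Lemma~\ref{lem:places}. The term $E^2_{0,0}$ shows that $\sO(\Sigma,Y)_n=\overline O$, which is finite. The same stratification of $\Conf\times\pi_0\Hur$ gives a spectral sequence whose $i$-th row is $\overline C$, and the projection induces the map of Lemma~\ref{lem:average}. It is therefore an isomorphism on $E^2$, and hence on the abutments. \qed

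\subsection{Counting the components}

For ordinary covers of the line, the group $H_2(S,c)$ measures the number of components with given degree and boundary monodromy \cite[\S4.4]{Seg}. Circles of every kind make this factor disappear. Let $\sO^*\subset\bigsqcup_n\sO(\Sigma,\{*\})_n$ be the set of stable components of the spaces $\Hur_n^*$.

\begin{proposition}\label{prop:components}
Let $\tau$ have level $1$. For each $n\in\Z$ and each lift of $\rho(\partial_0)$ to $S\rtimes\Aut(S)$, exactly one element of $\sO^*$ has degree $n$ and this monodromy along $\partial_0$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:places}, the maps $s_g$ define an action of $U$ on $\sO^*$. An element of $U$ changes the degree and the monodromy along $\partial_0$ by its image in $\Z\times S$. It suffices to show that the action is transitive and that $H_2(S,c)$ acts trivially.

Choose a spine of $\Sigma$ based at $*$. It consists of two loops for each handle, and of a lasso, made of a tail and a circle, for each boundary circle other than $\partial_0$. Its complement is a disc. Unbranched covers in $\Hur_0^*$ are the lifts $\psi$ of $\rho$ whose values on the lassos lie in prescribed $S$-conjugacy classes; such lifts exist. Moving all branch points off the spine and towards $J_0$ shows that every element of $\sO^*$ lies in the orbit of some $[\psi]$.

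Now add one branch point next to an edge of the spine, with any label $h\in c$ as seen along that edge, and move it across the edge. If the edge is a loop, the value of $\psi$ on it is multiplied by $h$. If it is a tail, the value on the lasso is conjugated by $h$. The other values do not change, and the new $[\psi]$ lies in the same orbit as the old one. As $c$ generates $S$, the action is transitive.

Let $x,y\in S$ commute, with $x\ne1$. Choose a circle of kind $x$ and a path to it as in Definition~\ref{def:level}. Since $\rho$ is trivial on this circle, we may slide the hole along loops and assume that the path is embedded. Take it as the tail of the first lasso of the spine. For $x'$ conjugate to $x$, let $\psi_{x'}$ take the value $x'$ on this lasso and fixed values on the other generators.

Moving a point with label $h$ once around the circle changes the pair $(h,x')$ into $(h',x'')$, where $x''=hx'h^{-1}$ and $h'=x''hx''^{-1}$. Therefore
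\[
[h]\cdot[\psi_{x'}]=[h']\cdot[\psi_{x''}].
\]
Let $\tilde x'\in S_c\subset U$ lift $x'$, and put $\tilde x''=[h]\tilde x'[h]^{-1}$. In $U$ we have $[h']\tilde x''=\tilde x''[h]=[h]\tilde x'$. So $\tilde x'^{-1}\cdot[\psi_{x'}]=\tilde x''^{-1}\cdot[\psi_{x''}]$. This element of $\sO^*$ thus depends only on the conjugacy class of $\tilde x'$ in $U$.

Apply this to lifts $\tilde x$ and $\tilde y\tilde x\tilde y^{-1}$ of $x$, where $\tilde y$ lifts $y$. We find that the central element $\tilde y\tilde x\tilde y^{-1}\tilde x^{-1}$ has a fixed point. By transitivity it acts trivially. These elements generate $H_2(S,c)$, by (S3).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:homology}]
By Proposition~\ref{prop:stability} and \S\ref{ss:stab}, the homology of $\Hur_n^*$ and of $\Conf_n(\Sigma)$ is already stable in degrees $i\le k-2$. Choose a monodromy along $\partial_0$ that represents $\tau(\partial_0)$. By Proposition~\ref{prop:components}, the covers in $\Hur_n^*$ with this monodromy form one component $W$. By Proposition~\ref{prop:value}, the composite
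\[
W\to\Hur_n(\Sigma,\tau)\to\Conf_n(\Sigma)
\]
is an isomorphism on $H_i$. Both arrows are surjective finite coverings, so both are onto in homology, with or without the coefficients $\sgn$. This gives (i), and (ii) follows from Proposition~\ref{prop:stability}(ii).
\end{proof}

\section{Flexibility of simple groups}\label{sec:flexible}

We fix a datum $(K,\rho,\cZ,Z_0)$ as in \S\ref{ss:flexible}. Let $X$ be the smooth projective curve with function field $K$, and let $\cS$ be the \'etale group scheme over $X\setminus Z_0$ obtained by twisting $S$ by $\rho$.

\subsection{Situation 1: $q$ is large}

\begin{lemma}\label{lem:betti}
If $\pi_1(\Sigma)$ has rank $r$, the total Betti number of a local system of rank $R$ on $\Conf_n(\Sigma)$ is at most $2^{2n+r}R$.
\end{lemma}

\begin{proof}
For the disc, the Fox--Neuwirth cells give the bound $2^nR$. Applying the stratification of \S\ref{ss:cut} $r$ times gives the bound $\binom{n+r}{r}2^nR$.
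\end{proof}

\begin{theorem}\label{thm:large}
If $q>(4|S|)^{8|S|}$ and $p\nmid|\Aut(S)|$, then $S$ is flexible over $\F_q$.
\end{theorem}

\begin{proof}
Note that $p\nmid|S|$, so $q$ is odd. Let $n$ be large. Implied constants may depend on the datum, but not on $n$.

\emph{Step 1: the local conditions.}
Put $k=\lfloor n/(2|S|)\rfloor-1$, so that $n/2>|S|k$. Enlarge $d$ so that $q^d\equiv1\pmod{|S|}$. Choose distinct places $z_x\in\cZ$, for $x\in S\setminus\{1\}$, whose degrees are multiples of $d$ between $2k$ and $2k+d|S|$. Let $Z=Z_0\cup\{z_x\}$ and $X^\circ=X\setminus Z$. Then $Z$ has at most $n+O(1)$ geometric points.

Fix a generator $\zeta$ of $\varprojlim_{p\nmid m}\mu_m(\Fbar_q)$. It determines a generator of each tame inertia group. At $z_x$, choose a homomorphism from a decomposition group to $\langle x\rangle$ that sends this generator to $x$. It exists because the residue field contains $\mu_{|S|}$, and it defines an $\cS$-torsor over the completion of $K$. At the places of $Z_0$, take the trivial torsor.

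For a geometric point $D$ of $\Conf_n(X^\circ)$, consider the $\cS$-torsors on the geometric curve $X^\circ\setminus D$ that have inertia generated by an element of $c$ at each point of $D$, and that agree with the chosen torsors on the inertia groups above $Z$. By (S2), the monodromy of such a torsor contains $S$, so the torsor has no nontrivial automorphisms. The order of $S\rtimes\Aut(S)$ is prime to $p$. By Grothendieck's theory of tame covers in families \cite[Exp.~XIII, \S2]{SGA1}, these torsors are therefore classified by a finite \'etale cover
\[
\pi:\mathcal H\to\Conf_n(X^\circ)
\]
defined over $\F_q$. An $\F_q$-point of $\mathcal H$ above a place $w$ of degree $n$ gives a cocycle satisfying Definition~\ref{def:flexible}. We must find such a point.

\emph{Step 2: passage to characteristic zero.}
Lift the curve $X_{\Fbar_q}$ and the points of $Z$ to the Witt vectors of $\Fbar_q$. The tame sheaf $\cS$ and the cover $\mathcal H$ lift too. The ordered configuration space of $X^\circ$ is the complement of a relative normal crossings divisor in a smooth proper scheme, namely a fibre of the forgetful map between moduli spaces of stable pointed curves \cite{Knu}. Finite \'etale covers of it thus have the same cohomology in both characteristics, equivariantly for the symmetric group, as in \cite[Proposition~7.7]{EVW}. Here and below, coefficients are $\lambda$-adic for a prime $\lambda\ne p$.

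Over $\C$, the curve $X^\circ$ is the interior of a surface $\Sigma$ of rank $r\le n+O(1)$, and $\mathcal H$ becomes a space $\Hur_n(\Sigma,\tau)$. We place $*$ on a circle coming from $Z_0$.

The type $\tau$ has level $k$. Indeed, the geometric point above $z_x$ used in Step~1 gives a circle of kind $x$. Since $\rho(\Gal_{K\Fbar_q})=\rho(\Gal_K)$, the kernel of $\rho$ contains an element acting on $\Fbar_q$ as the $j$-th power of Frobenius. Conjugating by it shows that the $j$-th conjugate of this point has kind $x^{q^{-j}}$, the exponent being taken modulo $|S|$. The map $x\mapsto x^q$ permutes $S\setminus\{1\}$. So the conjugates with $0\le j<2k$ provide $2k$ circles of each kind.

\emph{Step 3: vanishing.}
Write $\pi_*\Q_\lambda=\Q_\lambda\oplus\cL$. Let $\Lambda^a$ be the $a$-th exterior power of the permutation local system of rank $n$ on $\Conf_n$. We claim that
\begin{equation}\label{eq:vanishing}
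H^i(\Conf_n(\Sigma);\cL\otimes\Lambda^a)=0\qquad\text{for }i\le k-2\text{ and }0\le a\le n.
\end{equation}
The system $\Lambda^a$ is induced from the space of configurations with $a$ red and $n-a$ blue points, where it comes from the sign of the red points. One colour has at least $n/2$ points. Project to the configuration space of the other colour. A fibre is the configuration space of $\Sigma$ with additional holes. Prescribing the class $c$ at these holes gives again a type of level $k$.

If the fibre moves the blue points, the sign is constant on it, and Theorem~\ref{thm:homology}(i) shows that $\cL$ has no cohomology on it in degrees at most $k-2$. If it moves the red points, Theorem~\ref{thm:homology}(ii) shows the same for $\cL\otimes\sgn$. The Leray spectral sequence now gives \eqref{eq:vanishing}.

\emph{Step 4: the count.}
For a permutation $\sigma$ of $n$ letters with cycle lengths $n_1,n_2,\dots$, we have
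\[
\sum_a(-t)^a\Tr(\sigma\mid\Lambda^a)=\prod_j(1-t^{n_j}).
\]
The derivative at $t=1$ is $-n$ if $\sigma$ is an $n$-cycle, and $0$ otherwise. Let $\nu(w)$ be the number of $\F_q$-points of $\mathcal H$ above a place $w$ of $X^\circ$ of degree $n$. Then
\[
n\sum_{\deg w=n}(\nu(w)-1)=\sum_{a=0}^n(-1)^{a+1}a\sum_{D\in\Conf_n(X^\circ)(\F_q)}\Tr(\mathrm{Frob}_D\mid\cL\otimes\Lambda^a).
\]
The sheaves $\cL\otimes\Lambda^a$ have finite monodromy and are self-dual. By \eqref{eq:vanishing} and Poincar\'e duality, their compactly supported cohomology lies in degrees at most $2n-k+1$. By Deligne's theorem \cite{Del}, the Frobenius eigenvalues on it have absolute value at most $q^{n-(k-1)/2}$.

The rank of $\cL$ is at most $|S|^{n+r}$, and the ranks of the $\Lambda^a$ add up to $2^n$. By Lemma~\ref{lem:betti}, the sum of all the Betti numbers involved is $O((4|S|)^{2n})$. The trace formula gives
\[
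n\sum_{\deg w=n}(\nu(w)-1)=O\!\left(n\,q^n\left(\frac{(4|S|)^2}{q^{1/(4|S|)}}\right)^{\!n}\right).
\]
By our assumption on $q$, this is $o(q^n)$. There are $(1+o(1))q^n/n$ places of degree $n$. Hence $\nu(w)>0$ for some $w$.
\end{proof}

\subsection{Situation 2: defining characteristic}

Here we use a twisted form of the Lang torsor, in the spirit of \cite{Nori}.

\begin{proposition}\label{prop:lie}
If $p\ge5$ and $S$ is of Lie type in characteristic $p$, then $S$ is flexible over $\F_q$.
\end{proposition}

\begin{proof}
Write $S$ as the quotient of $\widetilde S=\bH(\F_p)$ by its centre, where $\bH$ is the Weil restriction to $\F_p$ of a simply connected absolutely almost simple group over a finite field. As $p\ge5$, Steinberg's description of automorphisms \cite[\S2.5]{GLS} identifies $\Aut(S)$ with $\Aut_{\F_p}(\bH)$. We can thus twist $\bH$ by $\rho$, and get a semisimple simply connected group scheme $\bH'$ over $X\setminus Z_0$.

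Let $F$ be the Frobenius endomorphism of $\bH$. The Lang map $h\mapsto h^{-1}F(h)$ commutes with $\Aut_{\F_p}(\bH)$. It therefore induces a map $\bH'\to\bH'$, which is a torsor under the twist of $\widetilde S$. Its fibre above $h\in\bH'(K)$ gives a cocycle with values in $\widetilde S$, and hence one with values in $S$.

For each place $v$, the isomorphism class of the fibre is a locally constant function of $h\in\bH'(K_v)$. The fibre is trivial for $h=1$, and it is unramified if $v\notin Z_0$ and $h$ is integral. Every torsor over $K_v$ occurs as a fibre, because $H^1(K_v,\bH')$ is trivial \cite{BT}.

Enlarge $d$ so that $q^d-1$ is divisible by the prime-to-$p$ part of $|\widetilde S|$. Choose distinct places $z_x\in\cZ$ of degree divisible by $d$, and one more place $z_0\in\cZ$. Lift each $x$ to $\tilde x\in\widetilde S$. By local class field theory, $K_{z_x}$ has a totally ramified extension with group $\langle\tilde x\rangle$. Choose $h_x\in\bH'(K_{z_x})$ whose fibre is the corresponding torsor.

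The group $\bH'$ is quasi-split at $z_0$, so each of its $K$-simple factors is isotropic there. By strong approximation \cite{Pra}, $\bH'(K)$ is dense in the adelic points away from $z_0$. Choose $h\in\bH'(K)$ close to $1$ at $Z_0$, close to $h_x$ at each $z_x$, and integral at all other places except $z_0$. The resulting cocycle satisfies Definition~\ref{def:flexible}, with no exceptional place.
\end{proof}

\subsection{Cyclic groups}

\begin{lemma}\label{lem:cyclic}
For each prime $\ell$, there is a homomorphism $\Gal_K\to\Z/\ell\Z$ that is ramified at some place of $\cZ$ and unramified outside $\cZ$.
\end{lemma}

\begin{proof}
If $\ell=p$, take the Artin--Schreier character of a function whose only pole is at a place of $\cZ$ and has order prime to $p$. If $\ell\ne p$, choose $t$ places of $\cZ$ whose residue fields contain $\mu_\ell$. The ray class group modulo these places is finitely generated and contains $(\Z/\ell\Z)^{t-1}$. For large $t$, it has a character of order $\ell$ that does not factor through $\Pic(X)$. We conclude by class field theory.
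\end{proof}

\section{From simple groups to all groups}\label{sec:tower}

Let $\varphi:\Gal_{\F_q(T)}\to G$ be a homomorphism to a finite group. For $b\in\Fbar_q^\times$, write $e_b$ for its ramification index at $T=b$.

\begin{definition}
The homomorphism $\varphi$ is \emph{well ramified} if it is unramified at $0$ and $\infty$, and if for all $b\in\Fbar_q^\times$, every prime $\ell\ne p$ dividing $e_b$ divides $\ord(b)$. It is \emph{admissible} if moreover it maps $\Gal_{\Fbar_q(T)}$ onto $G$.
\end{definition}

Admissibility passes to quotients of $G$. It is also preserved by pullback along $T\mapsto T^m$ when $p\nmid m$. Indeed, this map is \'etale away from $0$ and $\infty$, and $\ord(\beta^m)$ divides $\ord(\beta)$. It is totally ramified at $0$, where $\varphi$ is unramified, so surjectivity is preserved as well.

\begin{theorem}\label{thm:reduction}
If all nonabelian composition factors of a finite group $G$ are flexible over $\F_q$, then there is an admissible homomorphism to $G$. In particular, $G$ is regular over $\F_q$.
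\end{theorem}

The proof has three steps:
\begin{itemize}
\item Proposition~\ref{prop:lift} shows that embedding problems with abelian kernel have weak solutions after a pullback.
\item Proposition~\ref{prop:split} solves the split problems that we need.
\item An induction on $|G|$ combines the two.
\end{itemize}

\subsection{Removing the obstructions}

\begin{proposition}\label{prop:lift}
Let $1\to M\to G\to\overline G\to1$ be exact, where $M$ is an elementary abelian $\ell$-group. Let $\overline\varphi$ be an admissible homomorphism to $\overline G$. After pullback along $T\mapsto T^m$ for some $m$ prime to $p$, it lifts to a well ramified homomorphism to $G$.
\end{proposition}

\begin{proof}
Let $K_j=\F_q(T_j)$ with $T_0=T$. We take $T_j=T_{j+1}^\ell$ if $\ell\ne p$, and $T_j=T$ if $\ell=p$. Let $L_j|K_j$ be the $\overline G$-extension defined by $\overline\varphi$. Call a place of an extension of $K_j$ \emph{free at stage $j$} if the value of $T_j$ there lies in $\Fbar_q^\times$ and, when $\ell\ne p$, has order divisible by $\ell$. A place that is free at stage $j$ is free at all later stages. By admissibility, the ramification indices of $L_j|K_j$ at non-free places are prime to $\ell$.

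Let $\Omega_j$ be the maximal separable extension of $L_j$ unramified at the non-free places, and let $\Pi_j=\Gal(\Omega_j|K_j)$. Then $\Omega_j\subset\Omega_{j+1}$. A lift $\Pi_j\to G$ of $\overline\varphi$ is well ramified: it leaves the ramification indices unchanged at non-free places, and multiplies them by powers of $\ell$ at free places. The obstruction to such a lift lies in $H^2(\Pi_j,M)$. So it suffices to prove that
\begin{equation}\label{eq:cd}
\colim_jH^2(\Pi_j,M)=0.
\end{equation}

Let $E_j$ be the subfield of $L_j$ fixed by a given Sylow $\ell$-subgroup of $\overline G$, with $\mu_\ell$ adjoined if $\ell\ne p$. Let $R_j$ be the Dedekind ring of elements of $E_j$ that are regular at all non-free places. The $\ell$-extension $L_jE_j|E_j$ is unramified at those places, so $\Gal(\Omega_j|E_j)=\pi_1(\operatorname{Spec}R_j)$.

This subgroup of $\Pi_j$ has index prime to $\ell$, so restriction to it is injective on $H^2(\Pi_j,M)$. It acts on $M$ through the Sylow subgroup, so $M$ has a filtration with trivial quotients $\Z/\ell\Z$. Finally, $H^2(\pi_1(\operatorname{Spec}R_j),\Z/\ell\Z)$ injects into $H^2_{\text{\'et}}(R_j,\Z/\ell\Z)$. Thus \eqref{eq:cd} follows from
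\[
\colim_jH^2_{\text{\'et}}(R_j,\Z/\ell\Z)=0.
\]
If $\ell=p$, each term vanishes by the Artin--Schreier sequence. Assume $\ell\ne p$. By the Kummer sequence, we have to treat $\Pic(R_j)/\ell$ and $\Br(R_j)[\ell]$.

The group $\Pic(R_j)/\ell$ is zero. Otherwise, class field theory would give an everywhere unramified character $\chi$ of $\Gal_{E_j}$, of order $\ell$, that is trivial at every free place. The Kummer character of $T_j$ is ramified above $0$, so it is independent of $\chi$. By Chebotarev's theorem, both characters are nontrivial at some place not above $0$ or $\infty$. There, the value of $T_j$ is not an $\ell$-th power in the residue field, so its order is divisible by $\ell$. The place is free, which is a contradiction.

A class in $\Br(R_j)[\ell]$ has nonzero local invariants at finitely many places, all of them free. Let $z$ be one of these. At any place of $E_{j+a}$ above $z$, the value of $T_{j+a}$ has order divisible by $\ell^{a+1}$. The residue field there contains $\mu_{\ell^{a+1}}$, while that of $z$ contains $\mu_\ell$. For large $a$, the residue degree is therefore divisible by $\ell$. All local invariants then vanish, so the class is zero in $\Br(E_{j+a})$, and hence in its subgroup $\Br(R_{j+a})$.
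\end{proof}

\subsection{Split embedding problems}

\begin{proposition}\label{prop:split}
Let $\Gamma$ be a finite group with an admissible homomorphism $\varphi$, and let $N$ be a group with an action of $\Gamma$. Assume one of the following:
\begin{enumerate}
\item $N$ is a product of copies of a flexible nonabelian simple group $S$, permuted transitively by $\Gamma$;
\item $N=\F_\ell[\Gamma]$, which we regard as a product of copies of $S=\Z/\ell\Z$ indexed by $\Gamma$.
\end{enumerate}
Then there is an admissible homomorphism to $N\rtimes\Gamma$.
\end{proposition}

\begin{proof}
If $q$ is odd, first pull back along $T\mapsto T^2$. After that, $4$ divides $\ord(b)$ whenever $e_b$ is even. Let $L|\F_q(T)$ be the extension defined by $\varphi$. Let $\Gamma_1\subset\Gamma$ be the stabilizer of the first factor $S$ of $N$. Put $K=L^{\Gamma_1}$, and let $\rho$ be the action of $\Gal_K$ on that factor.

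\emph{The datum.}
Let $e$ be the prime-to-$p$ part of $4|S|$, and choose $d$ with $q^d\equiv1\pmod e$. Over $\F_{q^d}$, the compositum of $L$ with $T^{1/e}$ is regular with group $\Gamma\times\mu_e$. Apply Chebotarev's theorem to it. For every large $m$, we find an element $b$ of degree $dm$ over $\F_q$ whose Frobenius is trivial in $\Gamma$ and generates $\mu_e$. The place $T=b$ then splits completely in $L$, and $e$ divides $\ord(b)$.

Let $\cZ$ consist of one place of $K$ above each place so obtained. Let $Z_0$ be the set of places of $K$ above $0$, $\infty$ and the branch points of $L$. This is a datum. Let $\xi:\Gal_K\to S$ be given by Definition~\ref{def:flexible} in case (i), and by Lemma~\ref{lem:cyclic} in case (ii).

The $\Gal_{\F_q(T)}$-group $N$ is induced from the $\Gal_K$-group $S$. By Shapiro's lemma \cite[1.29]{BS}, $\xi$ gives a lift
\[
\Phi:\Gal_{\F_q(T)}\to N\rtimes\Gamma
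\]
of $\varphi$. On $\Gal_L$, the components of $\Phi$ are the conjugates of the homomorphism $\xi|_{\Gal_L}$ by representatives of $\Gamma/\Gamma_1$.

\emph{Surjectivity.}
Let $N'=\Phi(\Gal_{L\Fbar_q})\subset N$. The group $\Gal_{L\Fbar_q}$ contains the inertia groups at the places of $\cZ$. So $N'$ projects onto the first factor. This is clear in case (ii), and it follows from Definition~\ref{def:flexible}(a) and (S2) in case (i).

Choose a place $z\in\cZ$ at which $\xi$ is ramified, lying above a place $v$ of $\F_q(T)$ that is not below the exceptional place $w$. This is possible because $w$ occurs only in case (i), where there are several such $z$. The place $v$ splits completely in $K$, and $\xi$ is unramified at the other places above it. So inertia at $z$ gives a nontrivial element of $N'$ lying in the first factor.

The intersection of $N'$ with that factor is normal in it, so it is the whole factor. The group $\Phi(\Gal_{\Fbar_q(T)})$ normalizes $N'$ and permutes the factors transitively. Hence $N'=N$, and $\Phi$ maps $\Gal_{\Fbar_q(T)}$ onto $N\rtimes\Gamma$.

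\emph{Ramification.}
A coboundary is trivial on the kernel of $\rho$. So $\Phi$ and $\varphi$ have the same ramification index at every place that is below neither $\cZ$ nor $w$. This includes $0$ and $\infty$. At a point $b$ below $\cZ$, the inertia group of $\Phi$ lies in $N$, and $e$ divides $\ord(b)$. The required divisibility holds there too.

There remains the place below $w$, if it exists and is not below $\cZ$. In that case $q$ is odd, $\varphi$ is unramified at this place, and the inertia group of $\Phi$ is a $2$-group. The geometric points $b$ of this place all have the same order. If it is even, $\Phi$ is admissible.

If it is odd, substitute $-T$ for $T$. Then $-b$ has even order. For any other branch point $\beta$, the odd parts of $\ord(\beta)$ and $\ord(-\beta)$ agree. If the ramification index at $\beta$ is even, then $4$ divides $\ord(\beta)$, and hence $\ord(-\beta)$. So the new homomorphism is admissible.
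\end{proof}

\subsection{End of the proof}

\begin{proof}[Proof of Theorem~\ref{thm:reduction}]
We use induction on $|G|$, the trivial group being clear. Let $N$ be a minimal normal subgroup of $G$.

Suppose that $N$ is an elementary abelian $\ell$-group. By induction and Proposition~\ref{prop:lift}, there is a well ramified homomorphism to $G$ whose projection to $\overline G=G/N$ is admissible. Let $G'$ be the image of $\Gal_{\Fbar_q(T)}$. Then $G'N=G$, so $G'\cap N$ is normal in $G$. If $G'=G$, we are done. Otherwise $G'\cap N=1$, and $G\simeq N\rtimes\overline G$. As $N$ is a simple module, $G$ is a quotient of $\F_\ell[\overline G]\rtimes\overline G$. We conclude by Proposition~\ref{prop:split}(ii).

Suppose that $N$ is a power of a nonabelian simple group $S$. Let $\Gamma\subset G$ be minimal among the subgroups with $\Gamma N=G$. Every maximal subgroup of $\Gamma$ contains $\Gamma\cap N$, by minimality. So $\Gamma\cap N$ lies in the Frattini subgroup of $\Gamma$ and is nilpotent. Hence $\Gamma\ne G$, and the nonabelian composition factors of $\Gamma$ are those of $G/N$. By induction, there is an admissible homomorphism to $\Gamma$. The group $\Gamma$ permutes the factors of $N$ transitively, and $G$ is a quotient of $N\rtimes\Gamma$. We conclude by Proposition~\ref{prop:split}(i).
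\end{proof}

Together with Theorem~\ref{thm:large} and Proposition~\ref{prop:lie}, this proves Theorem~\ref{thm:main}.

\end{document}
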